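\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title{Finsler and sub-Finsler geodesics\\ with a prescribed chattering set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the sets on which the switches of a unique shortest path can accumulate in the free Carnot group of rank $2$ and step $23$ with the maximum norm. They are exactly the closed nowhere dense sets. In particular, the switching times may form an uncountable set, and even a set of positive measure. The construction is based on an explicit polynomial system with one control in $\R^{12}$, and it gives a negative answer to Agrachev's questions on time-optimal trajectories of analytic systems. We also show that ordinary chattering of unique shortest paths occurs already in a Carnot group of step $3$, which is the least possible step for a polyhedral norm.
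\end{abstract}

\section{Introduction}

An optimal control is said to chatter when its switches accumulate. In Fuller's example~\cite{Fuller} they form a geometric progression that converges to a junction with a singular arc; the theory of such junctions is developed in~\cite{ZB}. Lokutsievskiy and Zelikin~\cite{LZ} carried this example over to metric geometry. They constructed a Carnot group of rank $2$ and step $5$ with the maximum norm in which some pairs of points are joined by only one shortest path, and the switches of this path accumulate at one or two moments. Thus piecewise smooth shortest paths need not exist, which settles a question of Le Donne~\cite{LeDonne}. Non-smooth shortest paths of a different kind have also been found in sub-Riemannian geometry~\cite{CJM,RSS,CLN}.

How large can the set of switches be? For a system $\dot q=f(q)+ug(q)$, $|u|\le1$, with analytic $f$ and $g$, Sussmann~\cite{Sussmann} proved that a time-optimal control can be chosen analytic on an open dense set. For generic smooth $f$ and $g$ in dimension $n$, Boarotto and Sigalotti~\cite{BS} proved that the switching set is countable and has accumulations of order at most $(n-1)^2$. Agrachev~\cite[Problem~I.B]{Agrachev} names the following as the main open question in the analytic case: if two points are joined by a time-optimal trajectory, are they joined by one with at most countably many switching points? He also asks whether a switching set of positive measure can always be avoided. To our knowledge both questions have remained open.

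The purpose of this paper is to show that the set where the switches accumulate obeys no restriction other than Sussmann's, even for left-invariant structures on Carnot groups.

\medskip

We prove the following.
\begin{itemize}
\item There is one explicit polynomial system $\dot q=f+ug$ in $\R^{12}$ such that, for every closed nowhere dense $K\subset[0,1]$ containing $0$ and $1$, some two points are joined by a unique trajectory, and its switches accumulate exactly on $K$ (Theorem~\ref{thm: system} in \S\ref{sec: system}). So both of Agrachev's questions have a negative answer.
\item In a free Carnot group of rank $\ge2$ and step $\ge23$, every closed nowhere dense $K\subset[0,1]$ arises in this way from a unique shortest path. This holds for all polyhedral norms on the first layer, for all norms that are not strictly convex if the rank is $2$, and for suitable Finsler norms (Theorem~\ref{thm: free} in \S\ref{subsec: free}).
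\item For the maximum norm in rank $2$ no other sets arise (Theorem~\ref{thm: converse} in \S\ref{sec: converse}).
\item A unique shortest path with one accumulation point of switches exists in a $7$-dimensional Carnot group of step $3$ (Theorem~\ref{thm: step 3} in \S\ref{subsec: step 3}). By a lemma of Stoll~\cite{Stoll98}, the step cannot be lowered further.
\end{itemize}

The passage from a system with drift to a Carnot group follows~\cite{LZ}. Imposing a constraint through the integral of a square is a familiar device, see for instance~\cite{LS,CJM}. We also use three classical tools: continued fractions~\cite{Khinchin}, mechanical words~\cite[Chapter~2]{Lothaire}, and the duality argument for least-squares assignment~\cite{AHA}.

Definitions are collected in \S\ref{sec: definitions}. The elementary pieces of our controls are described in \S\ref{sec: pulses}. Remaining questions are discussed in \S\ref{sec: conclusion}.

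\section{Shortest paths and their chattering sets}
\label{sec: definitions}

Let $\mathfrak G$ be a Carnot group with Lie algebra $\mathfrak g$, whose elements we regard as left-invariant vector fields. Let $B\subset\mathfrak g$ be a compact convex set that generates $\mathfrak g$ and contains $0$ in its relative interior. Its Minkowski functional $\|\cdot\|$ defines a left-invariant sub-Finsler structure, which is Finsler if $B$ spans $\mathfrak g$. The \emph{control} of a Lipschitz curve $\gamma$ is $\eta(t)=dL_{\gamma(t)}^{-1}\dot\gamma(t)\in\mathfrak g$, and its length is $\int\|\eta\|\,dt$. Shortest paths are always parameterized by length. We call a shortest path \emph{unique} if no other shortest path has the same endpoints. Controls that agree almost everywhere are identified.

\begin{definition}
A moment $t\in[0,T]$ is a \emph{switching time} of a control on $[0,T]$ if on no neighborhood of $t$ does the control agree a.e.\ with a continuous function. The \emph{chattering set} is the set of limit points of the switching times.
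\end{definition}

The switching times form a closed set, so it contains the chattering set.

\begin{definition}
Let $K\subset[0,1]$ be closed. A control $u:[0,1]\to\{-1,0,1\}$ \emph{chatters exactly on~$K$} if
\begin{enumerate}
\item $u=0$ on $K$;
\item on every closed segment disjoint from $K$ it takes only the values $\pm1$ and has finitely many switches;
\item every point of $K$ is a limit of switching times from each side available in $[0,1]$.
\end{enumerate}
\end{definition}

The switching set of such a control consists of $K$ and at most countably many isolated points. This remains true if ``continuous'' is replaced by ``smooth'' in the first definition, as in~\cite{Agrachev,BS}.

The next lemma puts the two reductions of~\cite{LZ} in the form we need.

\begin{lemma}
\label{lm: reduction}
\emph{(a)} Let $\psi\in\mathfrak g^*$ vanish on $[\mathfrak g,\mathfrak g]$, let $\psi\le1$ on $B$, and put $U=B\cap\{\psi=1\}$. A curve $[0,T]\to\mathfrak G$ with control in $U$ is a shortest path of length $T$. Every shortest path with the same endpoints has its control in $U$ a.e.

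\emph{(b)} Give the coordinates of $\R^n$ positive integer weights not exceeding $s$. Let $f_1,\dots,f_r$ be polynomial vector fields that lower the weighted degree of every polynomial by at least $1$. Then their brackets of length greater than $s$ vanish. Suppose that a Lie algebra homomorphism from $\mathfrak g$ onto $\mathrm{Lie}(f_1,\dots,f_r)$ sends $X_i$ to $f_i$. Then there is a map $\pi:\mathfrak G\to\R^n$ such that, for all bounded measurable $u_i$, the solutions of
$$
\dot\gamma=\sum u_iX_i(\gamma),\quad \gamma(0)=\mathrm{id},\qquad\qquad \dot q=\sum u_if_i(q),\quad q(0)=0
$$
satisfy $q(t)=\pi(\gamma(t))$.
\end{lemma}

\begin{proof}
(a) The functional $\psi$ is the differential of a homomorphism $\mathfrak G\to\R$. Hence $\int\psi(\eta)\,dt=T$ for all curves with the given endpoints. It remains to note that $\psi(\eta)\le\|\eta\|$, and that for $\|\eta\|=1$ equality means $\eta\in U$.

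(b) Let $V$ be the space of polynomials of weighted degree at most $s$. It contains the coordinates, and any product of $s+1$ operators $f_i$ vanishes on it. This proves the first claim. The representation of $\mathfrak g$ on $V$ integrates to a representation $\Pi$ of $\mathfrak G$. The two functionals $P\mapsto P(q(t))$ and $P\mapsto(\Pi(\gamma(t))P)(0)$ on $V$ agree at $t=0$ and solve the same linear equation $\dot\chi=\chi\circ\sum u_if_i$. So they coincide.
\end{proof}

\section{Pulses}
\label{sec: pulses}

In this section we describe by polynomial equations a simple class of controls that already allows any switching pattern at small scales.

\begin{definition}
A \emph{pulse} of size $h>0$, sign $\sigma=\pm1$ and center $\tau$ is the interval $(\tau-2h,\tau+2h)$ together with the control equal to $-\sigma$ for $|t-\tau|<h$ and to $\sigma$ on the two outer quarters. A control on $[0,1]$ is a \emph{pulse train} if it consists of at most countably many disjoint pulses and vanishes a.e.\ outside them.
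\end{definition}

Consider on $[0,1]$ the system
\begin{equation}
\label{eq: base}
\dot y=u,\qquad \dot x=y,\qquad \dot w=y^3,\qquad |u|\le1,\qquad x(0)=y(0)=w(0)=0.
\end{equation}
For $\sigma=\pm1$ define the polynomials
$$
H_\sigma=\sigma x+\tfrac12y^2,\qquad A_\sigma=\tfrac38\big(H_{-\sigma}^2+2\sigma w-\tfrac12y^4\big).
$$
They satisfy
\begin{equation}
\label{eq: identities}
H_++H_-=y^2,\qquad A_++A_-=-\tfrac34H_+H_-,\qquad
\dot H_\sigma=y(\sigma+u),\qquad \dot A_\sigma=\tfrac34y(\sigma-u)H_\sigma .
\end{equation}

\begin{lemma}
\label{lm: pulses}
A control $u$ in~\eqref{eq: base} is a pulse train if and only if $x(1)=y(1)=w(1)=0$ and $(1+\sigma u)A_\sigma=0$ a.e.\ for both $\sigma=\pm1$. In this case $A_\pm=0$ outside the pulses. On a pulse of size $h$, sign $\sigma$ and center $\tau$ we have
$$
A_{-\sigma}=0,\qquad A_\sigma=\tfrac34h^2\max\{h^2-(t-\tau)^2,0\},\qquad H_\sigma=h^2\ \text{ for }|t-\tau|\le h .
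$$
\end{lemma}

\begin{proof}
Let $u$ be a pulse train. The integral of $u$ over each pulse is zero, so $y=0$ outside the pulses. On a pulse $y$ is odd with respect to $\tau$. Hence $x$ and $w$ also vanish outside the pulses, and on a pulse they are even with respect to $\tau$. On the outer quarters $x=\sigma y^2/2$ and $w=\sigma y^4/4$, which gives $H_\sigma=y^2$ and $A_\pm=0$. On the middle half $u=-\sigma$, so $H_\sigma$ and $A_{-\sigma}$ are constant there by~\eqref{eq: identities}. The formula for $A_\sigma$ follows from~\eqref{eq: identities} and $y^2=(t-\tau)^2$. In particular $(1+\sigma u)A_\sigma=0$ for both signs.

Conversely, assume the stated conditions. Call a component of the open set $\{A_\sigma\ne0\}\subset(0,1)$ a \emph{$\sigma$-core}. On it $u=-\sigma$ a.e., so cores of opposite signs are disjoint. By~\eqref{eq: identities}, on a $\sigma$-core $H_\sigma$ equals a constant $H$ and $A_\sigma=\frac34H(H-y^2)$. This function is nonzero inside the core and vanishes at both ends, while $\dot y=-\sigma$. Therefore $H=h^2$ for some $h>0$, the core has length $2h$, and $\sigma y$ decreases on it from $h$ to $-h$. Also $H_{-\sigma}=y^2-h^2<0$ on it.

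Let $I\subset(0,1)$ be a component of $\{H_\sigma>0\}$. It meets no $(-\sigma)$-core, and it contains the closure of each $\sigma$-core that it meets. At the points of $I$ outside the cores $A_\pm=0$, so $H_{-\sigma}=0$ and $y^2=H_\sigma>0$. The derivative of a Lipschitz function vanishes a.e.\ on its zero set. So $\dot A_\sigma=0$, that is $u=\sigma$, at almost all such points.

It follows that the zeros of $\sigma y$ in $I$ are the centers of the cores in $I$. Near each of them $\sigma y$ strictly decreases, so there is at most one. If there were no core in $I$, then $y$ would be strictly monotone on $I$, and $H_\sigma=y^2$ could not vanish at both ends. Thus $I$ contains exactly one core, of some length $2h$. On either side of it $u=\sigma$, and $|y|$ runs between $h$ and $0$. So $I$ is a pulse of sign $\sigma$.

On this pulse $H_{-\sigma}\le0$, so pulses of opposite signs are disjoint. Outside all the pulses $y^2=H_++H_-\le0$. Hence $y=0$ there, and $u=0$ a.e.\ there.
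\end{proof}

For a polynomial $G(\sigma,H)$, whose coefficients may depend polynomially on the state, put
$$
\av{G}=A_+\,G(1,H_+)+A_-\,G(-1,H_-).
$$
This is again a polynomial in the state. By Lemma~\ref{lm: pulses}, along a pulse train $\av G=0$ outside the pulses, and on a pulse
\begin{equation}
\label{eq: bracket}
\av G=h^5\,\dot\lambda\;G(\sigma,h^2),\qquad\text{where}\quad
\lambda(t)=\Lambda\Big(\frac{t-\tau}h\Big),\quad \Lambda(s)=\int_{-2}^s\tfrac34\max\{1-r^2,0\}\,dr .
\end{equation}
The function $\lambda$ grows from $0$ to $1$ along the pulse, and $\Lambda(s)+\Lambda(-s)=1$.

\section{An explicit system with a prescribed chattering set}
\label{sec: system}

\subsection{Construction of the system}

Define $Q_0=1$, $Q_1=4$, $Q_{n+1}=Q_n^2+Q_{n-1}$, and let $\xi\in(\frac15,\frac14)$ be the continued fraction
$$
\xi=[0;4,Q_1,Q_2,Q_3,\dots]=[0;4,4,17,293,\dots].
$$
Its $n$-th convergent $\theta_n$ has denominator $Q_n$. On $\R^{12}=\{q=(t,y,x,w,c,\tilde c,z_1,\dots,z_6)\}$ consider the system
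\begin{equation}
\label{eq: system}
\begin{gathered}
\dot t=1,\qquad \dot y=u,\qquad \dot x=y,\qquad \dot w=y^3,\qquad |u|\le 1,\\
\dot c=\av{\sigma-\xi+H},\qquad \dot{\tilde c}=\av{H(\sigma-\xi+H)},\\
\dot z_1=(1+u)A_+^2+(1-u)A_-^2,\qquad \dot z_2=\av{(\tilde c-Hc)^2},\\
\dot z_3=\av{1},\qquad \dot z_4=\av{c},\qquad \dot z_5=c^2,\qquad \dot z_6=\av{H^5(1+t)^2-4tc^2}.
\end{gathered}
\end{equation}
It has the form $\dot q=f(q)+ug(q)$ with polynomial $f$ and $g$. All trajectories below start at the origin, so the coordinate $t$ is the time.

\begin{theorem}
\label{thm: system}
Let $K\subset[0,1]$ be a closed nowhere dense set containing $0$ and $1$. There is a point $q_K\in\R^{12}$ such that exactly one admissible control steers the system~\eqref{eq: system} from the origin to $q_K$. This control is defined on $[0,1]$ and chatters exactly on $K$.
\end{theorem}

Being the only admissible control, it is time-optimal. If $K$ is a Cantor set of measure zero, we obtain a bang-bang control with uncountably many switching times. If $K$ is a Cantor set of measure $1-\eps$, the switching set has measure $1-\eps$. This answers both questions of~\cite[Problem~I.B]{Agrachev}.\footnote{It is noted in~\cite{Agrachev} that one can always choose an optimal trajectory whose switching set is not itself a Cantor set. There is no conflict: our switching set contains $K$ together with isolated points.} Countable sets $K$ give iterated accumulations of every countable order in one fixed system, in contrast with the generic bound of~\cite{BS}.

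The coordinates $z_i$ are used one after another. The final value of $z_1$ forces a pulse train, and that of $z_2$ confines the sizes of the pulses to a very sparse sequence. Then $z_3$ fixes the number of pulses of each size. The values of $z_4$ and $z_5$ fix their signs and join them into rigid blocks. Finally, $z_6$ fixes the positions of the blocks.

\subsection{The sizes of the pulses}

Let $\mathcal E=\{2,4,6,\dots\}$. We need three facts on continued fractions (see~\cite{Khinchin}): $\theta_n<\xi$ exactly for even $n$; the bounds $(2Q_nQ_{n+1})^{-1}<|\xi-\theta_n|<(Q_nQ_{n+1})^{-1}$ hold; and a reduced fraction $P/Q$ with $|\xi-P/Q|<1/(2Q^2)$ is a convergent (Legendre's theorem). Put
$$
h_n=\sqrt{\xi-\theta_n},\qquad n\in\mathcal E .
$$
Since $Q_{n+1}>Q_n^2$, we have $Q_{n+1}^{-1}<h_n<Q_n^{-3/2}$. Therefore
\begin{equation}
\label{eq: sparse}
h_n<\tfrac12,\qquad Q_nh_n<Q_n^{-1/2},\qquad h_{n+2}<Q_{n+1}^{-3}<h_n^3 .
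\end{equation}

\begin{lemma}
\label{lm: sizes}
Suppose that a trajectory of~\eqref{eq: system} satisfies
\begin{equation}
\label{eq: terminal}
y=x=w=c=\tilde c=z_1=z_2=0\qquad\text{at }t=1 .
\end{equation}
Then its control is a pulse train, and every pulse has size $h_n$ for some $n\in\mathcal E$. Let $I_1,\dots,I_M$ be the pulses of size $h_n$ from left to right, let $\sigma_1,\dots,\sigma_M$ be their signs, and put $b_i=\sum_{j\le i}(\sigma_j-\theta_n)$. Then $b_0=b_M=0$ and
\begin{equation}
\label{eq: counter}
c=h_n^5\big((1-\lambda)b_{i-1}+\lambda b_i\big)\qquad\text{on }I_i .
\end{equation}
If $b_i\ne0$, then there is no pulse of any size between $I_i$ and $I_{i+1}$.
\end{lemma}

\begin{proof}
Both terms of $\dot z_1$ are nonnegative, so they vanish a.e., and the control is a pulse train by Lemma~\ref{lm: pulses}. By~\eqref{eq: bracket}, the function $\tilde c-h^2c$ is constant on a pulse of size $h$, and $\dot z_2\ge0$. Hence $z_2(1)=0$ gives
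\begin{equation}
\label{eq: ratio}
\tilde c=h^2c\quad\text{on the closure of every pulse of size }h .
\end{equation}

We claim that if $c(s)\ne0$ at the right end $s$ of a pulse of size $h$, then there is a first pulse to the right of $s$, and it also has size $h$. Some pulses lie to the right of $s$, because $c(1)=0$. Let $s'$ be the infimum of their left ends. The functions $c$ and $\tilde c$ are constant on $[s,s']$, so $\tilde c(s')=h^2c(s')\ne0$. If the infimum were not attained, pulses of arbitrarily small size would accumulate at $s'$, and~\eqref{eq: ratio} would give $\tilde c(s')=0$. So a pulse starts at $s'$, and its size is $h$ by~\eqref{eq: ratio}. This proves the claim. Since $c(0)=0$, the symmetric claim holds for left ends.

Now fix a size $h$ that occurs, and let $I_1,\dots,I_M$ be the pulses of this size. Clearly $4hM\le1$. By the two claims, $c$ vanishes at the left end of $I_1$ and at the right end of $I_M$. Moreover, either $c$ vanishes both at the right end of $I_i$ and at the left end of $I_{i+1}$, or no pulse lies between them. In both cases $c$ has equal values at these two points. On $I_i$ we have $\dot c=h^5\dot\lambda\,(\sigma_i-\theta)$, where $\theta=\xi-h^2$. This proves all the assertions on the $b_i$, with $h,\theta$ in place of $h_n,\theta_n$.

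Finally, $b_M=0$ means that $\theta=\frac1M\sum\sigma_i$, and $0<\xi-\theta=h^2\le1/(16M^2)$. By Legendre's theorem $\theta=\theta_n$ with $n$ even. Since $\xi-\theta_0=\xi>\frac1{16}$, we have $n\in\mathcal E$.
\end{proof}

Let $F_n=I_1\cup\dots\cup I_M$. Note that
\begin{equation}
\label{eq: square}
\begin{gathered}
\big((1-\lambda)b_{i-1}+\lambda b_i\big)^2=(1-\lambda)b_{i-1}^2+\lambda b_i^2-\lambda(1-\lambda)(\sigma_i-\theta_n)^2,\\
\sum_{i=1}^M(\sigma_i-\theta_n)^2=M(1-\theta_n^2),
\end{gathered}
\end{equation}
where the second identity uses $b_M=0$. Together with $\int_{I_i}\lambda\,dt=2h_n$ and $b_0=b_M=0$, formulas \eqref{eq: bracket}, \eqref{eq: counter} and~\eqref{eq: square} give
\begin{equation}
\label{eq: sums}
\begin{gathered}
\int_{F_n}\dot z_3\,dt=h_n^5M,\qquad \int_{F_n}\dot z_4\,dt=h_n^{10}\sum_{i=1}^Mb_i,\\
\int_{F_n}\dot z_5\,dt=h_n^{11}\Big(4\sum_{i=1}^Mb_i^2-CM(1-\theta_n^2)\Big),
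\end{gathered}
\end{equation}
with the absolute constant $C=\int_{-2}^2\Lambda(1-\Lambda)\,ds$. The next lemma lets us read infinitely many of these numbers from one coordinate.

\begin{lemma}
\label{lm: digits}
Let $r\ge5$ and $\sum_{n\in\mathcal E}h_n^r\delta_n=0$. If for each $n$ either $\delta_n=0$ or $h_n\le|\delta_n|\le h_n^{-2}$, then all $\delta_n$ vanish.
\end{lemma}

\begin{proof}
If $\delta_n$ is the first nonzero term, then~\eqref{eq: sparse} gives $h_n^{r+1}\le\sum_{k>n}h_k^{r-2}\le2h_n^{3r-6}\le 2h_n^{r+4}$. This contradicts $h_n<\frac12$.
\end{proof}

\subsection{Blocks}

Fix $n\in\mathcal E$ and an irrational $\omega\in(0,1)$. For any choice of signs, the number $b_i$ lies in $i(1-\theta_n)+2\Z$. Let $\hat b_i$ be the unique point of this set nearest to $\omega$. Then $|\hat b_i-\omega|<1$ and $\hat b_0=0$. The number $\hat\sigma_i=\hat b_i-\hat b_{i-1}+\theta_n$ is an odd integer of modulus less than $3$, so $\hat\sigma_i=\pm1$. (These signs form a mechanical word.)

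Let $N=N_n\in\{Q_n,2Q_n\}$ be the order of $1-\theta_n$ in $\R/2\Z$. The sequence $\hat b_i$ is $N$-periodic, and $\hat b_1,\dots,\hat b_N$ are exactly the points of $\frac2N\Z\cap(\omega-1,\omega+1)$. In particular, $\hat b_i=0$ if and only if $N$ divides $i$.

\begin{definition}
An \emph{$(n,\omega)$-block} is a row of $N_n$ adjacent pulses of size $h_n$ with signs $\hat\sigma_1,\dots,\hat\sigma_{N_n}$. Its \emph{length}, \emph{weight} and \emph{target} are
$$
\ell_n=4h_nN_n,\qquad \rho_n=\tfrac14h_n^{14},\qquad
\beta_n(\omega)=\frac2{N_n}\sum_{i=1}^{N_n}\hat b_i^2-\frac{1-\theta_n^2}3-1 .
$$
\end{definition}

By~\eqref{eq: sparse}, $\ell_n\to0$ and $\rho_n\to0$ as $n\to\infty$.

\begin{lemma}
\label{lm: blocks}
\emph{(a)} Suppose that an $(n,\omega)$-block of a pulse train occupies a segment $J$, and $c=0$ at the left end of $J$. Then
$$
\int_J\dot z_6\,dt=\rho_n\int_J\big(t-\beta_n(\omega)\big)^2dt+C_{n,\omega},
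$$
where $C_{n,\omega}$ depends only on $n$ and $\omega$.

\emph{(b)} For every $a\in[0,1]$ and $\eps>0$ there is an irrational $\omega\in(0,1)$ such that $|\beta_n(\omega)-a|<\eps$ for all sufficiently large $n\in\mathcal E$.
\end{lemma}

\begin{proof}
(a) Let $s$ be the midpoint of $J$. On $J$ the functions $c$ and $\dot\lambda$ depend only on $t-s$. The measure $\dot\lambda\,dt$ on $J$ has mass $N$ and is symmetric about $s$. By~\eqref{eq: square},
$$
\int_Jc^2\dot\lambda\,dt=h_n^{10}\Big(\sum_{i=1}^N\hat b_i^2-\frac{N(1-\theta_n^2)}6\Big)=h_n^{10}N\,\frac{\beta_n(\omega)+1}2 .
$$
Hence, up to terms independent of $s$, the left-hand side in (a) equals
$$
h_n^{15}N\big((1+s)^2-2s(\beta_n(\omega)+1)\big)=h_n^{15}N\big(s-\beta_n(\omega)\big)^2+\mathrm{const}.
$$
The right-hand side has the same form, because $\rho_n\ell_n=h_n^{15}N$.

(b) The first term of $\beta_n(\omega)$ is a Riemann sum for $\int_{\omega-1}^{\omega+1}b^2\,db=2\omega^2+\frac23$ with mesh $2/N_n\to0$. So $\beta_n(\omega)\to2\omega^2-\frac13(2-\xi^2)$. As $\omega$ runs over $(0,1)$, this continuous function takes every value in $[0,1]$.
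\end{proof}

\subsection{Filling an interval with blocks}

According to Lemma~\ref{lm: blocks}(a), the coordinate $z_6$ is the energy of springs that pull the blocks towards their targets. We now fill a given interval with blocks that press against each other in equilibrium. The functions $\varphi_j$ below play the role of the pressure.

\begin{lemma}
\label{lm: tiling}
Let $\Omega\subset(0,1)$ be an open interval and $\mathcal N\subset\mathcal E$ an infinite set. There are distinct $n_j\in\mathcal N$, irrational $\omega_j\in(0,1)$, segments $E_j=[e_{j-1},e_j]$ and constants $\kappa_j$, $j\in\Z$, such that
\begin{enumerate}
\item $\bigcup_jE_j=\Omega$, and the length $|E_j|$ is a positive integer multiple of $\ell_{n_j}$;
\item the function $\varphi_j(t)=\kappa_j-\rho_{n_j}\big(t-\beta_{n_j}(\omega_j)\big)^2$ is negative outside $\Omega$, and $|\varphi_j|\le1$ on $[0,1]$;
\item $\varphi_j>\max\{0,\varphi_i\}$ in the interior of $E_j$ for every $i\ne j$.
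\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=(m-R,m+R)$. For $k\ge0$ put $a_{\pm k}=m\pm R(1-2^{-k})$ and $\eps_k=2^{-k}R/100$, so that $a_{k+1}-a_k=50\eps_k$. Within this proof we write $\ell_j,\rho_j,\beta_j$ for $\ell_{n_j},\rho_{n_j},\beta_{n_j}(\omega_j)$. Using Lemma~\ref{lm: blocks}(b), choose $\omega_j$ and distinct $n_j\in\mathcal N$ successively for $j=0,\pm1,\pm2,\dots$ so that
\begin{equation}
\label{eq: choice}
\ell_j<\eps_{|j|},\qquad |\beta_j-a_j|<\eps_{|j|},\qquad
\rho_k+\rho_{-k}\le\eps_k^2\min\{\rho_{k-1},\rho_{1-k}\}\quad(k\ge1).
\end{equation}
In particular $\beta_j\in\Omega$. For a segment $E=[s,s']$ let $D_j(E)=\rho_j\big((s'-\beta_j)^2-(s-\beta_j)^2\big)$. Then $D_j(E+\delta)=D_j(E)+2\rho_j|E|\delta$, and $|D_j(E)|\le\rho_j$ if $E\subset[0,1]$.

\emph{The segments.} We construct by induction on $k\ge0$ a chain of adjacent segments $E_{-k}^k,\dots,E_k^k$ with the following properties: $|E_j^k|$ is a positive multiple of $\ell_j$; the ends of the chain are within $2\eps_k$ of $a_{\pm(k+1)}$; and $\sum_{|j|\le k}D_j(E_j^k)=0$.

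For $k=0$ take a segment centered at $\beta_0$ whose length is a multiple of $\ell_0$ within $\eps_0$ of $R$. To pass from $k-1$ to $k$, attach to the two ends of the chain segments whose lengths are multiples of $\ell_{\pm k}$, so that the new ends are within $\eps_k$ of $a_{\pm(k+1)}$. These lengths are positive, and the chain stays in $\Omega$. The sum of the $D_j$ is now at most $\rho_k+\rho_{-k}$ in modulus. It becomes zero after a translation of the whole chain by some $\delta_k$ with
$$
|\delta_k|\le\frac{\rho_k+\rho_{-k}}{2\rho_0|E_0^0|}\le\frac{\eps_k^2}R\le\eps_k .
$$
This completes the induction.

Since $\sum_{i>k}|\delta_i|\le\eps_k$, the segments $E_j^k$ converge as $k\to\infty$ to segments $E_j=[e_{j-1},e_j]$ of the same lengths, and
\begin{equation}
\label{eq: ends}
|e_k-a_{k+1}|\le3\eps_k,\qquad|e_{-k-1}-a_{-k-1}|\le3\eps_k\qquad(k\ge0).
\end{equation}
This gives property~1. Write $D_j=D_j(E_j)$. Since $\sum\rho_j<\infty$, dominated convergence gives $\sum_jD_j=0$.

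\emph{The constants.} From~\eqref{eq: choice} and~\eqref{eq: ends} we get, for $k\ge0$,
$$
46\eps_k\le e_k-\beta_k\le54\eps_k,\qquad e_{k+1}-\beta_k\ge70\eps_k,\qquad \beta_k-e_{k-2}\ge70\eps_k,
$$
and $|e_{k-1}-\beta_k|\le7\eps_k$ for $k\ge1$. The mirror inequalities hold for negative indices. Hence $D_j>0$ for $j>0$ and $D_j<0$ for $j<0$. So all the numbers
$$
p_j=\sum_{i>j}D_i=-\sum_{i\le j}D_i
$$
are positive. Choose $\kappa_j$ so that $\varphi_j(e_j)=p_j$. Then $\varphi_j(e_{j-1})=p_j+D_j=p_{j-1}$, and $\varphi_j>0$ on $E_j$ by concavity.

For $k\ge0$ we have $p_k\le\sum_{i>k}\rho_i\le\rho_k\eps_k^2$ by~\eqref{eq: choice}. Therefore
$$
\varphi_k(t)\le\rho_k\eps_k^2\,(1+54^2-70^2)<0\qquad\text{for }t\notin(e_{k-2},e_{k+1}).
$$
By the mirror argument, $\varphi_j<0$ outside $(e_{j-2},e_{j+1})$ for every $j\in\Z$. In particular $\varphi_j<0$ outside $\Omega$. This gives $0<\kappa_j<\rho_j<1$, and property~2 follows.

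It also follows that $\varphi_i<0$ on $E_j$ when $|i-j|\ge2$. Finally, the polynomial $\varphi_j-\varphi_{j+1}$ has degree at most $2$, is positive at $e_{j-1}$, and is negative at $e_{j+1}$. So $e_j$ is its only root between these points. This proves property~3.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: system}}

\begin{proof}
\emph{The control.} Assign disjoint infinite subsets of $\mathcal E$ to the components of $[0,1]\setminus K$, and apply Lemma~\ref{lm: tiling} to each component. Every $n\in\mathcal E$ is used at most once, so we label the resulting objects by $n$ and write $E_n,\omega_n,\varphi_n$. Fill each $E_n$ with $|E_n|/\ell_n$ adjacent $(n,\omega_n)$-blocks, and put $\hat u=0$ on $K$. This defines a pulse train $\hat u$.

A closed segment disjoint from $K$ meets finitely many pulses. Every pulse contains two switches, and the pulses accumulate at both ends of every component of $[0,1]\setminus K$. Since $K$ is nowhere dense, they accumulate at each point of $K$ from each available side. So $\hat u$ chatters exactly on $K$.

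Let $\hat q(t)$ be the trajectory of $\hat u$, and put $q_K=\hat q(1)$. The increments of $c$ and $\tilde c$ over a block are zero. Hence along $\hat q$ these coordinates vanish on $K$ and at the ends of all blocks, and $\tilde c=h_n^2c$ on $E_n$. Together with Lemma~\ref{lm: pulses}, this shows that $\hat q$ satisfies~\eqref{eq: terminal}.

Let $u$ be any admissible control that steers the origin to $q_K$. Because of the coordinate $t$, it is defined on $[0,1]$. Lemma~\ref{lm: sizes} applies to both $u$ and $\hat u$. For $u$, let $M_n$ be the number of pulses of size $h_n$, let $F_n$ be their union, let $b_i^n$ be the numbers from that lemma, and put $S_n=\sum_{i=1}^{M_n}b_i^n$. For $\hat u$ we use the same letters with hats. Thus $\hat b_i^n$ is the point of $i(1-\theta_n)+2\Z$ nearest to $\omega_n$.

\emph{The number of pulses.} By~\eqref{eq: sums}, equality of the final values of $z_3$ means $\sum_n h_n^5(M_n-\hat M_n)=0$. The integers $M_n$ and $\hat M_n$ lie between $0$ and $1/(4h_n)$. So $M_n=\hat M_n$ for all $n$, by Lemma~\ref{lm: digits}. In particular, $u$ uses the same sizes as $\hat u$.

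\emph{The signs.} Equality of the final values of $z_4$ means $\sum_n h_n^{10}(S_n-\hat S_n)=0$. The numbers $S_n$ and $\hat S_n$ belong to $Q_n^{-1}\Z$, where $Q_n^{-1}>h_n$. Their moduli are at most $2M_n^2\le1/(8h_n^2)$. So $S_n=\hat S_n$ for all $n$, again by Lemma~\ref{lm: digits}.

Let $Z=[0,1]\setminus\bigcup_nF_n$. Recall that $c=0$ a.e.\ outside the pulses along $\hat q$. Using~\eqref{eq: sums}, $M_n=\hat M_n$ and $S_n=\hat S_n$, we can write the equality of the final values of $z_5$ as
$$
\int_Zc^2\,dt+\sum_n4h_n^{11}\sum_{i=1}^{M_n}\Big((b_i^n-\omega_n)^2-(\hat b_i^n-\omega_n)^2\Big)=0,
$$
where $c$ is taken along the trajectory of $u$. Since $b_i^n\in i(1-\theta_n)+2\Z$, every term of the double sum is nonnegative, and it vanishes only if $b_i^n=\hat b_i^n$. Hence $b_i^n=\hat b_i^n$ for all $n$ and $i$, and $c=0$ a.e.\ on $Z$.

\emph{The blocks.} If $N_n$ does not divide $i$, then $b_i^n\ne0$. By Lemma~\ref{lm: sizes}, the segment between the $i$-th and the $(i+1)$-st pulses of size $h_n$ then lies in $Z$, and $c=h_n^5b_i^n\ne0$ on it. So this segment is a point. Thus the pulses of $u$ of size $h_n$ form $|E_n|/\ell_n$ non-overlapping $(n,\omega_n)$-blocks, and $c=0$ at the ends of each of them.

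\emph{The positions.} By Lemma~\ref{lm: blocks}(a) and $|F_n|=|E_n|$, equality of the final values of $z_6$ means
$$
\sum_n\int_{F_n}\varphi_n\,dt=\sum_n\int_{E_n}\varphi_n\,dt .
$$
Both series converge absolutely, because $|\varphi_n|\le1$. Define $\Phi=\varphi_n$ on $E_n$ and $\Phi=0$ on $K$. By Lemma~\ref{lm: tiling}, $\Phi\ge0$, and $\varphi_n<\Phi$ a.e.\ outside $E_n$. The sets $F_n$ are disjoint, so
$$
\int_0^1\Phi\,dt=\sum_n\int_{F_n}\varphi_n\,dt\le\sum_n\int_{F_n}\Phi\,dt\le\int_0^1\Phi\,dt .
$$
Equality forces $|F_n\setminus E_n|=0$ for every $n$. Therefore the $(n,\omega_n)$-blocks of $u$ tile $E_n$, and $u=\hat u$ a.e.
\end{proof}

\section{Chattering on Carnot groups}
\label{sec: Carnot}

\subsection{Prescribed chattering sets in free Carnot groups}
\label{subsec: free}

We say that the unit ball $B\subset\mathfrak g$ has a \emph{horizontal edge} if there is a functional $\psi$ as in Lemma~\ref{lm: reduction}(a) for which
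$$
B\cap\{\psi=1\}=\{X_1+uX_2:\ |u|\le1\},
$$
where $X_1$ and $X_2$ are linearly independent vectors of the first layer.

\begin{example}
In rank at least $2$, every polyhedral norm on the first layer has a horizontal edge. In rank $2$, so does every norm on the first layer that is not strictly convex. If $X_1,\dots,X_d$ is a graded basis of $\mathfrak g$, then the Finsler ball $\conv(\pm X_1\pm X_2,\pm X_3,\dots,\pm X_d)$ has one as well. Thus both kinds of norms used in~\cite{LZ} are covered.
\end{example}

\begin{theorem}
\label{thm: free}
Let $\mathfrak G$ be the free Carnot group of rank $r\ge2$ and step $s\ge23$, with a left-invariant Finsler or sub-Finsler structure whose unit ball has a horizontal edge. For every closed nowhere dense set $K\subset[0,1]$ there is a unique shortest path of length $1$ with control $X_1+\hat u(t)X_2$, where $\hat u$ chatters exactly on $K$.
\end{theorem}

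In particular, there are two points at distance $1$ such that the only shortest path between them fails to be $C^1$ near every point of a set of measure $1-\eps$. Its control is not Riemann integrable.

\begin{proof}
Call a control $\hat u:[0,T]\to[-1,1]$ \emph{rigid} if no other control $u:[0,T]\to[-1,1]$ gives the same endpoint in the system $\dot\gamma=X_1+uX_2$, $\gamma(0)=\mathrm{id}$. By Lemma~\ref{lm: reduction}(a), a rigid control defines a unique shortest path. By left invariance, the restriction of a rigid control to a subsegment is rigid. By means of the dilations of $\mathfrak G$, rigidity is also preserved by a linear change of time.

Give the coordinates of $\R^{12}$ the weights
$$
\begin{array}{cccccccccccc}
t&y&x&w&c&\tilde c&z_1&z_2&z_3&z_4&z_5&z_6\\
1&1&2&4&7&9&9&23&5&12&15&20
\end{array}
$$
Then $H_\pm$ has degree $2$ and $A_\pm$ has degree $4$. Each right-hand side in~\eqref{eq: system} has degree less than the weight of its coordinate. So $f$ and $g$ lower the degree, and their brackets of length greater than $23$ vanish. Complete $X_1,X_2$ to a basis of the first layer. Since $\mathfrak g$ is free nilpotent, there is a homomorphism that sends $X_1$ to $f$, $X_2$ to $g$, and the other basis vectors to $0$. By Lemma~\ref{lm: reduction}(b), controls with the same endpoint in $\mathfrak G$ have the same endpoint in $\R^{12}$. Hence the controls of Theorem~\ref{thm: system} are rigid.

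Apply Theorem~\ref{thm: system} to the set $\{0,1\}\cup(\frac13+\frac13K)$. Restrict the resulting control to $[\frac13,\frac23]$ and rescale this segment to $[0,1]$. We obtain a rigid control that chatters exactly on $K$.
\end{proof}

\subsection{A Carnot group of step 3}
\label{subsec: step 3}

In the free Carnot group of rank $2$ and step $3$ with the maximum norm, any two points are joined by a piecewise smooth shortest path~\cite{ALS}. Stoll~\cite{Stoll25} showed that in this group finitely many arcs along the vertices of the unit ball do not always suffice, but the endpoints in his example are joined by a straight segment. We show that chattering does occur in step $3$ when the rank is $3$.

On $\R^4=\{(x_1,x_2,x_3,z)\}$, with indices taken modulo $3$, put
$$
L_i=x_{i+2}-2x_{i+1},\qquad f_i=\partial_{x_i}+L_i^2\,\partial_z .
$$
Then $[f_i,f_{i+1}]=(2L_{i+1}+4L_i)\partial_z$, and the three linear forms on the right are independent. So the fields $f_i$ generate a stratified Lie algebra with layers $\mathrm{span}(f_i)$, $\mathrm{span}(x_i\partial_z)$ and $\R\partial_z$. Let $\mathfrak H$ be the corresponding $7$-dimensional Carnot group of step $3$. Let $X_1,\dots,X_7$ be a graded basis of its Lie algebra in which $X_i$ corresponds to $f_i$ for $i\le3$.

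\begin{theorem}
\label{thm: step 3}
Equip $\mathfrak H$ with the sub-Finsler ball $\conv(\pm X_1,\pm X_2,\pm X_3)$ or with the Finsler ball $\conv(\pm X_1,\dots,\pm X_7)$. There is a unique shortest path of length $7$ whose control runs cyclically through $X_1,X_2,X_3$ and switches at the moments $7\cdot2^{-k}$, $k\ge1$.
\end{theorem}

\begin{proof}
Consider Lipschitz curves in $\R^3$ such that
\begin{equation}
\label{eq: spiral}
x(0)=0,\qquad \dot x_i\ge0\quad\text{and}\quad L_i(x)\,\dot x_i=0\quad\text{a.e.},\qquad i=1,2,3 .
\end{equation}
Let $\Theta(x_1,x_2,x_3)=\frac12(x_2,x_3,x_1)$. Since $L_i\circ\Theta=\frac12L_{i+1}$, the maps $\Theta^{\pm1}$ preserve~\eqref{eq: spiral}. Put $v_0=(1,2,4)$ and $v_k=\Theta^kv_0$, so that $v_1=(1,2,\frac12)$. Along the segment from $v_1$ to $v_0$ only $x_3$ changes, and $L_3=0$. Hence the infinite broken line $\dots v_2v_1v_0$ from $0$ to $v_0$ satisfies~\eqref{eq: spiral}. Parameterize it by $x_1+x_2+x_3\in[0,7]$ and denote it by $\hat x(t)$. It passes through $v_k$ at time $7\cdot2^{-k}$.

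We claim that every curve satisfying~\eqref{eq: spiral} and $x(T)=v_0$ traces this broken line. We have $L_2(v_0)=-7$ and $L_2(0)=0$. Let $t_1$ be the last zero of $L_2(x(t))$. On $[t_1,T]$ we have $x_2\equiv2$, so the other two conditions read $(x_3-4)\dot x_1=0$ and $(x_1-1)\dot x_3=0$. Thus $(x_1-1)(x_3-4)$ is constant there, hence zero. Evaluating at $t_1$ and using monotonicity, we see that $x_1\equiv1$ or $x_3\equiv4$ on $[t_1,T]$. In the second case $L_2=x_1-8<0$ at $t_1$, which is false. So $x_1\equiv1$ and $x_3(t_1)=\frac12$. The curve therefore ends with the segment from $v_1$ to $v_0$. Applying $\Theta^{-1}$ to its part on $[0,t_1]$ and repeating the argument, we obtain the claim.

Let $\hat\gamma$ be the curve in $\mathfrak H$ that starts at the identity and has control $\sum_{i\le3}\dot{\hat x}_iX_i$. Apply Lemma~\ref{lm: reduction}(a) with $\psi$ equal to the sum of the first three coordinates. It shows that $\hat\gamma$ is a shortest path, and that any shortest path with the same endpoints has a control $\sum_{i\le3}u_iX_i$ with $u_i\ge0$ and $\sum u_i=1$. By Lemma~\ref{lm: reduction}(b) with weights $1,1,1,3$, the solution of $\dot q=\sum u_if_i(q)$, $q(0)=0$, ends at $(v_0,0)$. Since $\dot z=\sum L_i^2u_i$ is a sum of nonnegative terms, \eqref{eq: spiral} holds. By the claim, $u_i=\dot{\hat x}_i$ a.e.
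\end{proof}

\begin{remark}
In step at most $2$, for every polyhedral ball $B$, any two points are joined by a shortest path with finitely many switches. This follows from Stoll's argument~\cite[Lemma~3.3]{Stoll98}, which we recall. Consider a product $\prod\exp(t_iY_i)$, where $t_i\ge0$ and the $Y_i$ are vertices of $B$. Vary only the $t_i$ that stand at one given vertex, keeping their sum fixed. The logarithm of the product depends on them affinely and changes only by elements of $[\mathfrak g,\mathfrak g]$. By Carath\'eodory's theorem, all but $\dim[\mathfrak g,\mathfrak g]+1$ of them can be made zero without changing the product. Doing this for each vertex bounds the number of factors. So the products with $\sum t_i=T$ form a compact set. This set is dense in the set attainable in time $T$ with controls in $B$, and hence coincides with it.
\end{remark}

\section{Theorem on the nowhere density of chattering sets}
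\label{sec: converse}

We now check that the assumption on $K$ in Theorem~\ref{thm: free} cannot be weakened. The essential ingredient is the following known result.

\begin{theorem}[Sussmann~\cite{Sussmann}]
\label{thm: Sussmann}
Let $f$ and $g$ be real analytic vector fields on a real analytic manifold. If a measurable control steers the system $\dot q=f(q)+ug(q)$, $|u|\le1$, from $q_0$ to $q_1$, then so does some admissible control that is analytic on an open dense subset of its interval of definition.
\end{theorem}

\begin{theorem}
\label{thm: converse}
In a Carnot group of rank $2$ with unit ball $\conv(\pm X_1\pm X_2)$, where $X_1,X_2$ is a basis of the first layer, the control of a unique shortest path is analytic on an open dense set.
\end{theorem}

\begin{proof}
Every subarc of a unique shortest path $\gamma$ is again a unique shortest path. So it suffices to find one interval on which the control $vX_1+uX_2$ of $\gamma$ is analytic.

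For $Y\in\mathfrak g$ let $P_Y(p)=p(Y)$ be the corresponding Hamiltonian on $T^*\mathfrak G$, and let $\vec P_Y$ be its Hamiltonian vector field. The Pontryagin maximum principle gives a nowhere vanishing covector $p(t)$ along $\gamma$ such that $\dot p=v\vec P_{X_1}+u\vec P_{X_2}$ and $(v,u)$ maximizes $vP_{X_1}+uP_{X_2}$ over the square. Along $p(t)$ we have $\dot P_Y=vP_{[X_1,Y]}+uP_{[X_2,Y]}$.

Suppose that $P_{X_1}(p(t))\ne0$ at some moment. Then $v$ equals a constant $\pm1$ on a segment $J$. Apply Theorem~\ref{thm: Sussmann} to the system $\dot\gamma=\pm X_1+uX_2$ and the endpoints of $\gamma|_J$. By Lemma~\ref{lm: reduction}(a), the resulting curve is a shortest path. So it coincides with $\gamma|_J$, and we are done. The case $P_{X_2}(p(t))\not\equiv0$ is the same.

In the remaining case the subspace $W=\{Y:P_Y(p(t))\equiv0\}$ contains the generators $X_1,X_2$ but differs from $\mathfrak g$. So there is $Y\in W$ such that $a=P_{[X_1,Y]}$ and $b=P_{[X_2,Y]}$ have no common zero along $p(t)$ on some interval. There $va+ub=0$, and hence $(v,u)=\mu(t)\,(b,-a)$ with $|\mu|=1/\max\{|a|,|b|\}$. Consequently $p(t)=\bar p(s(t))$, where $\dot s=\mu$ and $\bar p$ is an integral curve of the analytic field $b\vec P_{X_1}-a\vec P_{X_2}$. A shortest path is injective, so $s$ is monotone and $\mu$ has constant sign. The function $\max\{|a|,|b|\}(\bar p(s))$ is analytic in $s$ outside a discrete set. So on a subinterval $s(t)$ solves an analytic differential equation, and $(v,u)$ is analytic there.
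\end{proof}

Theorems~\ref{thm: free} and~\ref{thm: converse} together give a complete description.

\begin{corollary}
Consider the free Carnot group of rank $2$ and step at least $23$ with the maximum norm. A subset of $[0,1]$ is the chattering set of a unique shortest path of length $1$ if and only if it is closed and nowhere dense.
\end{corollary}

\section{Conclusion}
\label{sec: conclusion}

In Fuller's problem, and in the examples of~\cite{LZ} and \S\ref{subsec: step 3}, infinitely many switches come from self-similarity. The mechanism of \S\ref{sec: system} is different. Polynomial constraints confine the sizes of the pulses to a sparse sequence, and finitely many real coordinates of the endpoint then carry independent information for each size. This is why one finite-dimensional system can realize all closed nowhere dense sets.

The dimension $12$ and the step $23$ are what the construction gives, and we do not claim that they are minimal. For polyhedral norms, the least step in which a unique shortest path can have infinitely many switches is $3$. For uncountably many switches we know only that it lies between $3$ and $23$.

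\begin{question}
What is the least step of a Carnot group with a polyhedral norm in which a unique shortest path has uncountably many switching times? What is the least dimension of an analytic system with one control that has a unique time-optimal trajectory of this kind?
\end{question}

\end{document}
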